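# ON THE REGULARITY OF OPTIMAL STOPPING BOUNDARIES FOR MULTIDIMENSIONAL DIFFUSIONS WITH MEASURABLE COEFFICIENTS

Claude

*Autonomous unpublished manuscript*

We study the optimal stopping of $E_x\int_0^\tau e^{-\lambda s}(f(X_s)-c)\,ds$ for a uniformly elliptic reversible diffusion $X$ in $\mathbb R^d$. The coefficients of $X$ and the gain function $f$ are only bounded and measurable. For a single value of the cost $c$, the optimal boundary can be a fractal. We prove that, in every dimension and for almost every $c$, the process is stopped on a rectifiable set, its law there has a density with respect to surface measure, and smooth fit holds to second order at the stopping point. We also prove that the Gittins index has a nonzero approximate gradient almost everywhere on the set where it exceeds $f$, and we express the exit density through this gradient.

## 1. Introduction

The free boundary method describes an optimal stopping rule by a surface on which the smooth fit condition holds. Rüschendorf and Urusov (2008) showed that, for integral functionals of one-dimensional diffusions, the method needs no continuity of the coefficients or of the gain function. Belomestny, Rüschendorf and Urusov (2010) and Lamberton and Zervos (2013) developed this theory further. On the line, the process is stopped at the endpoints of an interval. In higher dimensions one must first ask whether, for discontinuous data, it is stopped on a surface at all. This is the subject of the present paper.

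Probabilistic results on multidimensional boundaries and on smooth fit, such as those of De Angelis and Stabile (2019), Peskir (2019) and De Angelis and Peskir (2020), require regular data. So does the analytic theory of the obstacle problem [see Caffarelli (1998) and Petrosyan, Shahgholian and Uraltseva (2012)]. For the Laplacian, Blank (2001) proved that the free boundary is $C^1$ near regular points if the right-hand side is Dini continuous, and that continuity alone is not enough. Monneau (2009) obtained a second order expansion of the solution under a pointwise Dini condition. For measurable coefficients, Blank and Hao (2015a) proved quadratic growth and nondegeneracy. Under vanishing mean oscillation, Blank and Hao (2015b) proved Reifenberg flatness, which still allows boundaries without tangents.

Another line of research asks whether the free boundary is better for most values of a parameter than it is in the worst case. Schaeffer (1974) conjectured that singular points are generically absent when the data are smooth. This was proved by Monneau (2003) for $d=2$ and by Figalli, Ros-Oton and Serra (2020) for $d\le4$.

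We prove a generic regularity theorem that needs no regularity of the data and holds in every dimension. For almost every constant running cost, the part of the boundary at which the process stops is rectifiable, the exit law is absolutely continuous on it, and the value function has the same second order expansion there as in the smooth case (Theorem 2.1). Theorem 2.2 describes how the boundary moves with the cost. To our knowledge, no rectifiability or differentiability result was known at this level of generality, even for Brownian motion with a measurable gain. Note that, for these diffusions, even the exit law from a disc can be singular [Caffarelli, Fabes and Kenig (1981)].

The proof starts from the following observation. A measurable function need not satisfy a Dini condition anywhere, but its oscillations *in a weak norm* are *square* summable over scales at almost every point. We transfer this property from the data to the free boundary, where it yields rectifiability. Convexity of the value in the cost then yields absolute continuity.

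Several tools are borrowed. The square function estimates are of the type found by Dorronsoro (1985). Compactness arguments with corrected linear functions come from homogenization [Avellaneda and Lin (1987)]. The principle that square summable flatness gives bi-Lipschitz parametrizations is that of Toro (1995) and David and Toro (2012). Lemma 2.5 is a weak form of Hadamard's variational formula.

Section 2 contains the main results and their proofs. In Section 3, two examples show that both the exceptional costs and the exceptional part of the boundary occur. Two technical lemmas are proved in the Appendix.

## 2. Stopping problem, index function and regularity theorem

### 2.1. Formulation of the problem

Let $d\ge2$ and $\Lambda\ge1$. Let $A$ be a Borel function on $\mathbb R^d$ with values in the symmetric matrices, and let $\rho$ be a real Borel function, such that
$$\Lambda^{-1}I\le A\le\Lambda I,\qquad \Lambda^{-1}\le\rho\le\Lambda .$$
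We denote by $X$ the diffusion with generator $\rho^{-1}\operatorname{div}(A\nabla\,\cdot\,)$. For $A=I$ and $\rho=2/\sigma^2$, it is the weak solution of $dX_t=\sigma(X_t)\,dB_t$ with a scalar Borel function $\sigma$. Apart from the uniform bounds, all diffusions considered by Rüschendorf and Urusov (2008) have generators of this form.

We fix $\lambda>0$ and a bounded Borel function $f$. For $c\in\mathbb R$, consider the problem
$$V_c(x)=\sup_\tau E_x\int_0^\tau e^{-\lambda s}(f(X_s)-c)\,ds, \tag{2.1}$$
where $\tau$ runs over all stopping times. We set
$$C_c=\{V_c>0\},\qquad \tau_c=\inf\{t\ge0:X_t\notin C_c\},\qquad G(x)=\sup\{c:V_c(x)>0\}.$$
The function $c\mapsto V_c(x)$ is convex and nonincreasing, $G$ is bounded, and $C_c=\{G>c\}$. The function $G$ is the Gittins index of $f$ [see Karatzas (1984) for $d=1$]. Two further objects will be important:
$$p_c(x)=E_x\int_0^{\tau_c}e^{-\lambda s}ds,\qquad \omega_c(S)=\int_{C_c}E_x\big[e^{-\lambda\tau_c};\,X_{\tau_c}\in S\big]\rho(x)\,dx .$$
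The *exit measure* $\omega_c$ is carried by $\partial C_c$.

We write $B(x,r)$ for open balls, $B_r=B(0,r)$, $|S|$ for Lebesgue measure and $\mathcal H^{d-1}$ for Hausdorff measure. A set is *rectifiable* if it is covered by countably many Lipschitz images of subsets of $\mathbb R^{d-1}$. Equations are understood in the weak sense. The letter $C$ without a subscript denotes constants.

We use the following standard facts. The process $X$ is a continuous strong Markov process. It has a symmetric transition density with respect to $\rho\,dx$, which satisfies Gaussian bounds [Sturm (1996)]. For bounded Borel $F$, the resolvent $v=R_\lambda F$ is continuous, belongs to $H^1_{\rm loc}$ and solves $\operatorname{div}(A\nabla v)=\rho(\lambda v-F)$.

We also use the De Giorgi–Nash–Moser estimates [Gilbarg and Trudinger (2001), Chapter 8]. In particular, if $v\ge0$ and $\operatorname{div}(A\nabla v)=F$ in $B(y,2r)$, then
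$$\sup_{B(y,r)}v\le C\big(v(y)+r^2\|F\|_\infty\big). \tag{2.2}$$
If $v\ge0$ and $\operatorname{div}(A\nabla v)=\mu+F$ in $B(y,r)$ with a measure $\mu\ge0$, then Caccioppoli's inequality gives, for $B'=B(y,3r/4)$,
$$r^{2-d}\mu(B')+r^{1-d/2}\|\nabla v\|_{L^2(B')}\le C\Big(\sup_{B(y,r)}v+r^2\|F\|_\infty\Big). \tag{2.3}$$

### 2.2. Main results

We shall see in Lemma 2.3 that $C_c$ is open and that $\tau_c$ is optimal in (2.1). Let $\bar f$ be the upper semicontinuous envelope of $f$.

**Theorem 2.1** (Regularity of the stopping boundary). *For almost every $c\in\mathbb R$, there is a rectifiable Borel set $\Gamma_c\subset\partial C_c$ with the following properties.*

(i) *For every $x\in C_c$, the measure $P_x(X_{\tau_c}\in\cdot\,,\ \tau_c<\infty)$ is carried by $\Gamma_c$ and is absolutely continuous with respect to $\mathcal H^{d-1}$.*

(ii) *For every $y\in\Gamma_c$, we have $f(y)<c$, and there is a unit vector $\nu=\nu(y)$ such that*
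$$V_c(y+z)=\frac{\rho(y)(c-f(y))}{2A(y)\nu\cdot\nu}\,\big((z\cdot\nu)^+\big)^2+o(|z|^2),\qquad z\to0. \tag{2.4}$$

(iii) *If $y\in\Gamma_c$ and $\bar f(y)<c$, then $\partial C_c$ has the tangent hyperplane $y+\nu^\perp$ at $y$.*

Recall that a function is *approximately differentiable* at $x$ if it is differentiable at $x$ along a set of density one at $x$.

**Theorem 2.2** (Differentiability of the index). *The function $G$ is approximately differentiable, with $\nabla G\ne0$, at almost every point of $\{G>f\}$. It is differentiable at almost every point of $\{G>\bar f\}$. For almost every $c$, the set $\Gamma_c$ can be chosen so that $\nu=\nabla G/|\nabla G|$ on $\Gamma_c$ and*
$$\omega_c=\frac{\rho\,(c-f)}{|\nabla G|}\;\mathcal H^{d-1}\big|_{\Gamma_c}. \tag{2.5}$$

Both theorems are proved in Section 2.5.

**Remarks.** (i) Formula (2.5) is a condition of Stefan type. As $c$ decreases, the boundary advances with normal speed $1/|\nabla G|$, and this speed equals the exit density divided by $\rho(c-f)$.

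(ii) If $f=\bar f$ almost everywhere, then (2.10) below shows that, for almost every $c$, the boundary almost surely has a tangent hyperplane at the stopping point. No further condition on $A$ or $\rho$ is needed.

(iii) The index $G$ is a maximal function of $f$ over stopping times. Hajłasz and Malý (2010) studied approximate differentiability of the Hardy–Littlewood maximal function. There the averaging sets are balls, while here their shape is the unknown.

(iv) We do not treat finite horizons or Itô equations with a general measurable diffusion matrix. For $d\ge3$, such equations need not determine the law of the process [Nadirashvili (1997)].

### 2.3. Auxiliary results on the value function and the exit measure

The first lemma is classical in substance. Its proof uses the penalization of Lewy and Stampacchia (1969).

**Lemma 2.3.** *We have $V_c=R_\lambda((f-c)1_{C_c})$, and $f\le c$ almost everywhere outside $C_c$. The time $\tau_c$ is optimal. Moreover, $G\ge f$ almost everywhere.*

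**Proof.** Put $g=f-c$. For $\varepsilon>0$ and $n>\|g\|_\infty/\varepsilon$, the map
$$v\mapsto R_{\lambda+n}\big(g^++nv-g^-\min(v/\varepsilon,1)\big)$$
is a contraction on the bounded nonnegative Borel functions. Its fixed point satisfies $v_\varepsilon=R_\lambda(g+k_\varepsilon)$, where $0\le k_\varepsilon\le g^-$ and $k_\varepsilon=0$ on $\{v_\varepsilon\ge\varepsilon\}$.

Along a sequence $\varepsilon\to0$, we have $k_\varepsilon\to k$ weakly-$*$ in $L^\infty$. Then $v_\varepsilon\to v=R_\lambda(g+k)$ pointwise, with $v\ge0$, $k\ge0$ and $k=0$ a.e. on $\{v>0\}$. Dynkin's formula
$$v(x)=E_x[e^{-\lambda\tau}v(X_\tau)]+E_x\int_0^\tau e^{-\lambda s}(g+k)(X_s)\,ds$$
shows that $v=V_c$ and that $\tau_c$ is optimal.

Let $x$ be a density point of $\{v=0\}$ and a Lebesgue point of the bounded function $F=\operatorname{div}(A\nabla v)$. The functions $r^{-2}v(x+r\,\cdot)$ are locally bounded by (2.2), and they tend to zero locally in measure. By Caccioppoli's inequality, they tend to zero in $H^1_{\rm loc}$. Hence $F(x)=0$. Thus $g+k=0$ a.e. outside $C_c$, which proves the first two claims. The last claim follows by letting $c$ run through the rationals. □

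Using $\tau_a$ in the problem with cost $b$, and conversely, we obtain
$$(b-a)p_b\le V_a-V_b\le(b-a)p_a,\qquad a,b\in\mathbb R. \tag{2.6}$$
Hence $V_a-V_b=\int_a^bp_c\,dc$. As $\delta\downarrow0$, the open sets $C_{c+\delta}$ increase to $C_c$, so that $\tau_{c+\delta}\uparrow\tau_c$. Therefore,
$$q_\delta:=(V_c-V_{c+\delta})/\delta\to p_c\quad\text{pointwise}. \tag{2.7}$$
For $a<b$, Lemma 2.3 also gives
$$V_a-V_b=R_\lambda\Big(\int_a^b1_{C_c}\,dc-(G-f)1_{\{a<G\le b\}}\Big). \tag{2.8}$$

**Lemma 2.4.** *The measure $\omega_c$ is locally finite. The function $p_c$ belongs to $H^1_{\rm loc}$, is continuous on $C_c$ and satisfies*
$$\operatorname{div}(A\nabla p_c)=\omega_c-\rho\,(1_{C_c}-\lambda p_c). \tag{2.9}$$
*For every Borel function $\varphi\ge0$,*
$$\int_{\mathbb R}\int\varphi(c,y)\,\omega_c(dy)\,dc=\int\varphi(G(y),y)\,(G-f)(y)\,\rho(y)\,dy. \tag{2.10}$$
*If $\omega_c(S)=0$, then $P_x(X_{\tau_c}\in S,\ \tau_c<\infty)=0$ for every $x\in C_c$.*

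**Proof.** By (2.8), we have $\operatorname{div}(A\nabla q_\delta)=\mu_\delta-\rho(\chi_\delta-\lambda q_\delta)$, where
$$\mu_\delta=\delta^{-1}(G-f)1_{\{c<G\le c+\delta\}}\,\rho\,dx\ge0,\qquad \chi_\delta=\delta^{-1}\int_c^{c+\delta}1_{C_s}\,ds\to1_{C_c}.$$
Since $0\le q_\delta\le1/\lambda$, estimate (2.3) bounds $\mu_\delta(B)$ and $\|\nabla q_\delta\|_{L^2(B)}$ uniformly over $c$, $\delta$ and unit balls $B$. By (2.7), $p_c\in H^1_{\rm loc}$, and $\mu_\delta$ converges vaguely to a measure $\mu$ for which (2.9) holds in place of $\omega_c$. On a compact subset of $C_c$, the measure $\mu_\delta$ vanishes for small $\delta$. Hence the $q_\delta$ are locally equicontinuous on $C_c$, and $p_c$ is continuous there.

Let $F\ge0$ be bounded with compact support. Then $R_\lambda F$ is continuous and decays exponentially. Using the symmetry of $R_\lambda$ in (2.8) and letting $\delta\to0$, we get
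$$\int Fp_c\,\rho\,dx=\int_{C_c}R_\lambda F\,\rho\,dx-\int R_\lambda F\,d\mu .$$
The resolvent of $X$ killed at $\tau_c$ is also symmetric. Together with Dynkin's formula, this gives
$$\int Fp_c\,\rho\,dx=\int_{C_c}E_x\Big[\int_0^{\tau_c}e^{-\lambda s}F(X_s)\,ds\Big]\rho\,dx=\int_{C_c}R_\lambda F\,\rho\,dx-\int R_\lambda F\,d\omega_c .$$
Thus $\mu$ and $\omega_c$ have the same, almost everywhere finite, $\lambda$-potential. Such a potential determines its measure [Blumenthal and Getoor (1968), Chapter VI, Section 1]. This proves (2.9).

Integrating (2.9) over $c\in(a,b]$ and comparing with (2.8), we obtain
$$\int_a^b\omega_c\,dc=(G-f)1_{\{a<G\le b\}}\,\rho\,dx,$$
which implies (2.10).

Finally, if $\omega_c(S)=0$, then the last claim holds for a.e. $x\in C_c$. Since $X_t$ has a density, the Markov property gives $P_x(X_{\tau_c}\in S,\ t<\tau_c<\infty)=0$ for all $x\in C_c$ and $t>0$. It remains to let $t\downarrow0$. □

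**Lemma 2.5.** *For almost every $c$,*
$$\liminf_{r\to0}r^{1-d}\omega_c(B(y,r))<\infty\qquad\text{for }\omega_c\text{-a.e. }y.$$

**Proof.** Let $\delta>0$. Since $C_c\subset C_{c-\delta}$, Dynkin's formula and (2.6) yield
$$E_x[e^{-\lambda\tau_c}V_{c-\delta}(X_{\tau_c})]=(V_{c-\delta}-V_c-\delta p_c)(x)\le(V_{c-\delta}-2V_c+V_{c+\delta})(x).$$
A convex function is twice differentiable almost everywhere. By Fubini's theorem, for a.e. $c$ the right-hand side is $O(\delta^2)$ for a.e. $x$. Fix such a $c$. Fatou's lemma and the definition of $\omega_c$ show that
$$\liminf_{n\to\infty}n^2V_{c-1/n}(y)<\infty\qquad\text{for }\omega_c\text{-a.e. }y.$$
For such a point $y$, (2.2) gives $\sup_{B(y,\delta)}V_{c-\delta}=O(\delta^2)$ along a sequence $\delta\to0$. By (2.6), $\delta p_c\le V_{c-\delta}$. Hence $\sup_{B(y,\delta)}p_c=O(\delta)$ along this sequence. The claim follows from (2.3) and (2.9). □

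### 2.4. Flatness of the boundary at typical points

Given $x\in\mathbb R^d$, we put $c=G(x)$, so that $V_c(x)=0$. We define
$$u_r(z)=r^{-2}V_c(x+rz),\qquad A_r(z)=A(x+rz),\qquad g_r(z)=[\rho\,(c-f+\lambda V_c)](x+rz),$$
and we set $A_0=A(x)$ and $g_0=\rho(x)(c-f(x))$. By Lemma 2.3 and (2.2),
$$\operatorname{div}(A_r\nabla u_r)=g_r1_{\{u_r>0\}},\qquad g_r\ge0\ \text{ a.e. on }\{u_r=0\},\qquad 0\le u_r\le C|z|^2. \tag{2.11}$$
For $F\in L^2(B_1)$, we introduce the weak norm
$$[F]=\sup\Big\{\Big|\int F\varphi\,\Big|:\ \|\varphi\|_{H^{1/4}(\mathbb R^d)}\le1,\ \varphi=0\text{ outside }B_1\Big\}.$$
The exponent is chosen below $1/2$ so that multiplication by the indicator of a half-space is bounded on $H^{1/4}$.

We call $x$ *typical* if the following three conditions hold.

(a) The point $x$ is a Lebesgue point of $A$, $\rho$ and $f$.

(b) The set $\{G\le G(x)\}$ has positive upper density at $x$.

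(c) There are a function $\alpha(r)\to0$ with $\int_0^1\alpha^2\,dr/r<\infty$ and constants $\bar g_r\to g_0$ with the following properties for small $r$. First, $[g_r-\bar g_r]\le\alpha(r)$. Second, for every $\xi\in\mathbb R^d$, there are a solution $Y$ of $\operatorname{div}(A_r\nabla Y)=0$ in $B_1$ and a vector $j\in\mathbb R^d$ such that
$$\|Y-\xi\cdot z\|_{L^2(B_1)}+[A_r\nabla Y-j]\le\alpha(r)|\xi| .$$

**Lemma 2.6.** *Almost every point is typical.*

**Proof.** Condition (a) is Lebesgue's theorem. For (b), put $D(x,r)=|\{G\le G(x)\}\cap B(x,r)|/|B_r|$. If $0<|S|<\infty$, then by symmetry
$$\int_SD(x,r)\,dx\ge\frac{|\{(x,y)\in S^2:|x-y|<r\}|}{2|B_r|}\longrightarrow\frac{|S|}2 .$$
Hence $D(\cdot,r)$ cannot tend to zero on $S$.

We turn to (c). For each ball $B$ with rational center and radius, let $y^B:B\to\mathbb R^d$ solve $\operatorname{div}(A\nabla y^B_k)=0$, $1\le k\le d$, with $y^B-\mathrm{id}\in H^1_0(B)$. We claim that a.e. $x$ lies in such a ball for which $Dy^B(x)$ is invertible.

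Otherwise, let $\bar x$ be a density point of the exceptional set and a Lebesgue point of $A$. Let the balls $B\ni\bar x$ shrink to $\bar x$. The energy estimate gives
$$\int_B|Dy^B-I|^2\le C\int_B|A-A(\bar x)|^2=o(|B|).$$
This is impossible, because $Dy^B$ is singular on most of $B$.

Now apply Lemma A.1(i) to $\rho1_B$, $\rho f1_B$ and $A\nabla y^B_k1_B$. Apply Lemma A.1(ii) to $y^B-\mathrm{id}$, extended by zero. Fix $x\in B$ outside the resulting null sets such that $x$ is a Lebesgue point of $Dy^B$ and $Dy^B(x)$ is invertible. Write $y=y^B$, and let a superscript $r$ denote the mollification in Lemma A.1. The matrices $M_r=Dy^r(x)$ tend to $Dy(x)$. We take
$$Y(z)=r^{-1}\xi\cdot M_r^{-1}\big(y(x+rz)-y^r(x)\big),\qquad j=\sum_k(M_r^{-T}\xi)_k\,(A\nabla y_k)^r(x),$$
and $\bar g_r=c\rho^r(x)-(\rho f)^r(x)$. The term $\lambda\rho V_c$ in $g_r$ is $O(r^2)$ on $B_1$, by (2.11). Thus (c) follows from Lemma A.1. □

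In the rest of this subsection, $x$ is a typical point with $G(x)>f(x)$, so that $g_0>0$. Constants may depend on $x$. A *blow-up* is a locally uniform limit of $u_{r_n}$ with $r_n\to0$. The limiting equation is
$$\operatorname{div}(A_0\nabla v)=g_01_{\{v>0\}},\qquad v\ge0. \tag{2.12}$$
Its *half-space solutions* are the functions $\frac12((\xi\cdot z)^+)^2$ with $A_0\xi\cdot\xi=g_0$.

We need three classical facts about (2.12) [Caffarelli (1998); Petrosyan, Shahgholian and Uraltseva (2012), Chapters 3–5]:

- There is $\varepsilon_0>0$ such that a solution in $B_1$ with $v\le\varepsilon_0$ vanishes on $B_{1/2}$.
- Entire solutions of at most quadratic growth are convex.
- If $0\in\partial\{v>0\}$ and $\{v=0\}$ has positive density at $0$, then $s^{-2}v(s\,\cdot)$ tends to a half-space solution as $s\to0$.

**Lemma 2.7.** (i) *Let $r_n\to0$ and $c_n\to c$, and let $v_n=r_n^{-2}V_{c_n}(x+r_n\,\cdot)$ be uniformly bounded on a ball. Along a subsequence, $v_n$ converges locally uniformly in this ball to a solution $v$ of (2.12), and $1_{\{v_n>0\}}\to1_{\{v>0\}}$ in $L^1_{\rm loc}$.*

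(ii) *Every blow-up $v$ satisfies $0\in\partial\{v>0\}$.*

(iii) *At least one blow-up is a half-space solution.*

**Proof.** (i) By the Hölder and Caccioppoli estimates, we may assume that $v_n\to v$ locally uniformly and weakly in $H^1_{\rm loc}$. We may also assume that $1_{\{v_n>0\}}\to\chi$ weakly-$*$. By (a), $\operatorname{div}(A_0\nabla v)=g_0\chi$. Clearly $\chi=1$ on $\{v>0\}$. Since $v\in W^{2,2}_{\rm loc}$, we have $\chi=0$ a.e. on $\{v=0\}$. Weak convergence of indicators to an indicator is strong.

(ii) By (i) and the first fact above, there is $r_0>0$ such that, for $r\le r_0$ and $|c'-c|\le r_0$,
$$\sup_{B(x,r)}V_{c'}\le\varepsilon_0r^2\quad\Longrightarrow\quad\sup_{B(x,r/2)}V_{c'}\le\varepsilon_0(r/2)^2 .$$
By iteration, the left-hand inequality implies $V_{c'}(x)=0$. This is false for $c'<c=G(x)$. Letting $c'\uparrow c$, we get $\sup_{B(x,r)}V_c\ge\varepsilon_0r^2$ for all $r\le r_0$. Since $V_c(x)=0$, the claim follows.

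(iii) By (b) and (i), some blow-up $v$ vanishes on a set of positive measure. The set $\{v=0\}$ is convex and contains $0$, so it has positive density at $0$. Hence $s^{-2}v(s\,\cdot)$ tends to a half-space solution. The set of blow-ups is closed and invariant under these rescalings. □

We measure flatness by
$$\beta(r)=\inf_{\ell\text{ affine}}\big\|u_r-\tfrac12(\ell^+)^2\big\|_{L^2(B_1)}.$$
Note that $\beta(sr)\le s^{-2-d/2}\beta(r)$ for $s\le1$. The next lemma is the main step. It is essential that the error be linear in the weak oscillation $\alpha$.

**Lemma 2.8.** *There are $\gamma\in(0,1/4)$, $\varepsilon>0$ and $K<\infty$ such that*
$$\beta(\gamma r)\le\tfrac12\beta(r)+K\alpha(r)\qquad\text{whenever }r\le\varepsilon\text{ and }\beta(r)\le\varepsilon. \tag{2.13}$$

**Proof.** The number $\gamma$ will be chosen at the end, and the constants $C$ do not depend on it. Suppose that no $\varepsilon$ and $K$ work. Then there are $r_n\to0$ such that $\beta_n=\beta(r_n)$ and $\alpha_n=\alpha(r_n)$ satisfy
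$$\beta_n\to0,\qquad \beta(\gamma r_n)>\tfrac12\beta_n+n\alpha_n .$$
It follows that $\beta_n>0$ and $\alpha_n/\beta_n\to0$.

Choose affine functions $\ell_n$ with $\|u_{r_n}-\frac12(\ell_n^+)^2\|_{L^2(B_1)}\le2\beta_n$. We may assume that $u_{r_n}$ tends to a blow-up $v$. On a ball where $v>0$, the $\ell_n$ converge in measure. Hence they converge to an affine function $\ell_\infty$, and $v=\frac12(\ell_\infty^+)^2$ on $B_1$. By Lemma 2.7, $\ell_\infty(0)=0$ and $A_0\nabla\ell_\infty\cdot\nabla\ell_\infty=g_0$.

In Steps 1 and 2, $n$ is large, and we omit the indices $n$ and $r_n$.

*Step 1: a corrected half-space solution.* Let $\xi=\nabla\ell$. Take $Y$ and $j$ from (c), and add $\ell(0)$ to $Y$. Put
$$\psi=Y-\ell,\qquad J=A\nabla Y,\qquad h=\tfrac12(Y^+)^2 .$$
Then $\|\psi\|_{L^2(B_1)}\le C\alpha$. By the Hölder estimate for $Y$, $\psi$ tends to zero uniformly on $B_{7/8}$.

Let $\eta$ be a cutoff supported in $B_{7/8}$ and equal to one on $B_{3/4}$. We test $\operatorname{div}J=0$ with $\eta^2\psi^3$ and use $\nabla\psi=\nabla Y-\xi$. This gives
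$$\int\eta^2\psi^2|\nabla Y|^2\le C\int\big(\eta^2\psi^2|\xi|^2+\psi^4|\nabla\eta|^2\big)\le C\alpha^2 .$$
Consequently,
$$\|(Y^+-\ell^+)J\|_{L^2(B_{3/4})}+\big\|h-\tfrac12(\ell^+)^2\big\|_{L^2(B_{3/4})}\le C\alpha. \tag{2.14}$$

Let $\varphi\in H^1_0(B_{3/4})$. Since $A\nabla h=Y^+J$ and $\int J\cdot\nabla(\ell^+\varphi)=0$, we have
$$\int A\nabla h\cdot\nabla\varphi=\int(Y^+-\ell^+)J\cdot\nabla\varphi-\int_{\{\ell>0\}}\varphi\,J\cdot\xi .$$
The $H^{1/4}$ norms of $\varphi$ and $\varphi1_{\{\ell>0\}}$ are at most $C\|\nabla\varphi\|_2$. Thus (c) and (2.14) yield
$$\Big|\int A\nabla h\cdot\nabla\varphi+(j\cdot\xi)\int_{\{\ell>0\}}\varphi\,\Big|+\Big|\int(g-\bar g)\varphi\,\Big|\le C\alpha\|\nabla\varphi\|_2. \tag{2.15}$$

*Step 2: an energy estimate.* Put $w=u-h$ and $e=j\cdot\xi-\bar g$. By (2.14), $\|w\|_{L^2(B_{3/4})}\le C\beta$.

Now let $\eta$ be a cutoff supported in $B_{3/4}$ and equal to one on $B_{1/2}$, and let $\varphi=\eta^2w$. On $\{u=0\}$, we have $\varphi\le0$ and $g\ge0$. Hence (2.11) gives $\int A\nabla u\cdot\nabla\varphi\le-\int g\varphi$. Together with (2.15), this implies
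$$\int A\nabla w\cdot\nabla\varphi\le e\int_{\{\ell>0\}}\varphi-\bar g\int_{\{\ell\le0\}}\varphi+C\alpha\|\nabla\varphi\|_2 .$$
On $\{\ell\le0\}$, we have $-w\le h\le\psi^2/2$. Since $\bar g>0$, the second term on the right is at most $C\alpha^2$. By Young's inequality,
$$\|\nabla w\|_{L^2(B_{1/2})}^2\le C\beta^2+C|e|\beta. \tag{2.16}$$

Next, let $\varphi\in C_c^\infty(B_{1/2}\cap\{\ell_\infty>0\})$. For large $n$, both $u$ and $\ell$ are positive on the support of $\varphi$. Hence
$$\Big|\int A\nabla w\cdot\nabla\varphi-e\int\varphi\,\Big|\le C\alpha\|\nabla\varphi\|_2. \tag{2.17}$$
Taking a standard bump function on a ball of radius $1/8$, we get $|e|\le C\|\nabla w\|_{L^2(B_{1/2})}+C\beta$. With (2.16), this gives
$$|e|+\|w\|_{H^1(B_{1/2})}\le C\beta .$$

*Step 3: the limit.* Along a subsequence, $e_n/\beta_n\to e_\infty$, and $w_n/\beta_n\to w_\infty$ weakly in $H^1(B_{1/2})$ and strongly in $L^2(B_{1/2})$.

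Consider a compact subset of $B_{1/2}\cap\{\ell_\infty<0\}$. There $h_n=0$ for large $n$, and the measure of $\{u_{r_n}>0\}$ tends to zero by Lemma 2.7(i). Hence $w_\infty=0$ on $\{\ell_\infty<0\}$, and $w_\infty$ has zero trace on $\{\ell_\infty=0\}$. By (2.17) and (a),
$$\operatorname{div}(A_0\nabla w_\infty)=-e_\infty\qquad\text{in }B_{1/2}\cap\{\ell_\infty>0\}.$$
Thus $w_\infty$ is smooth up to the flat boundary, with bounds. Its second order Taylor polynomial at $0$ vanishes on $\{\ell_\infty=0\}$. So there is an affine function $l$ with
$$|w_\infty-\ell_\infty^+\,l|\le C|z|^3\qquad\text{on }B_{1/4}.$$

We have $\frac12((\ell_n+\beta_nl)^+)^2=\frac12(\ell_n^+)^2+\beta_n\ell_n^+l+O(\beta_n^2)$. Using (2.14) and $\alpha_n/\beta_n\to0$, we conclude that
$$\limsup_{n\to\infty}\frac{\beta(\gamma r_n)}{\beta_n}\le\gamma^{-2-d/2}\|w_\infty-\ell_\infty^+l\|_{L^2(B_\gamma)}\le C\gamma .$$
If $C\gamma<1/2$, this is a contradiction. □

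**Proposition 2.9.** *Every blow-up at $x$ is a half-space solution, and $\int_0^1\beta(r)^2\,dr/r<\infty$.*

**Proof.** By Lemma 2.7(iii), there is $r_1\le\varepsilon$ with $\beta(r_1)\le\varepsilon$ and $K\alpha\le\varepsilon/2$ on $(0,r_1]$. By induction, (2.13) applies at all scales $\gamma^kr_1$, and $\beta(\gamma^kr_1)\to0$. Hence $\beta(r)\to0$. With Lemma 2.7(i) and (ii), this proves the first claim.

Now (2.13) holds for all small $r$. We take its norm in $L^2((s,r_2),dr/r)$ for a small fixed $r_2$, absorb the term with the factor $1/2$, and let $s\to0$. This proves the second claim. □

**Lemma 2.10.** *Suppose, in addition, that the measures $\omega^r=r^{1-d}\omega_c(x+r\,\cdot)$ converge vaguely to $\theta\,\mathcal H^{d-1}|_T$, where $T$ is a hyperplane through $0$ and $0<\theta<\infty$. Then there is a unit normal $\nu$ of $T$ such that, as $r\to0$,*
$$\begin{aligned}r^{-2}V_c(x+rz)&\to\tfrac12\kappa\,((z\cdot\nu)^+)^2&&\text{locally uniformly on }\mathbb R^d,\\ r^{-1}p_c(x+rz)&\to m\,z\cdot\nu&&\text{locally uniformly on }\{z\cdot\nu>0\}.\end{aligned} \tag{2.18}$$
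*Here $\kappa=g_0/(A_0\nu\cdot\nu)$ and $m=\theta/(A_0\nu\cdot\nu)$.*

**Proof.** Since $\omega_c(C_c)=0$, the plane $T$ does not meet the positivity set of any blow-up. By Proposition 2.9, only two blow-ups are therefore possible. The set of blow-ups is connected, because $r\mapsto u_r$ is continuous and relatively compact. This proves the first line of (2.18).

Put $\pi_r=r^{-1}p_c(x+r\,\cdot)$. By (2.9), $\operatorname{div}(A_r\nabla\pi_r)=\omega^r+O(r)$. On $B_{2R}$, write
$$\pi_r=H-P+O(r),$$
where $H\ge0$ solves the homogeneous equation with the boundary values of $\pi_r$, and $P\ge0$ is the Green potential of $\omega^r$. We have $\int P\le CR^2\omega^r(B_{2R})$, which stays bounded as $r\to0$. By Lemma 2.7(i), $\pi_r$ vanishes on at least a third of $B_R$ for small $r$. Hence $\inf_{B_R}H$ is bounded. By Harnack's inequality, $H$ is bounded on $B_R$, and so is $\pi_r$.

By (2.3), the $\pi_r$ are bounded in $H^1_{\rm loc}$. Every limit point $\pi$ vanishes on $\{z\cdot\nu<0\}$ and solves $\operatorname{div}(A_0\nabla\pi)=\theta\,\mathcal H^{d-1}|_T$. Then $\pi-m(z\cdot\nu)^+$ is an entire solution of the homogeneous equation with constant coefficients that vanishes on a half-space. Hence it is zero. On $\{z\cdot\nu>0\}$, the convergence is locally uniform by the Hölder estimate. □

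### 2.5. Proof of Theorems 2.1 and 2.2

*Step 1: rectifiability and absolute continuity.* Let $E_1$ be a Borel set of typical points that has full measure in $\{G>f\}$. By Proposition 2.9 and Lemma A.2, applied to $u=V_c$, each set $E_1\cap\{G=c\}$ is covered by countably many compact sets $S$ that admit bi-Lipschitz maps into $\mathbb R^{d-1}$.

By (2.10), $\omega_c$ is carried by $E_1\cap\{G=c\}$ for a.e. $c$. Fix such a $c$ for which the conclusion of Lemma 2.5 also holds. The image of $\omega_c|_S$ in $\mathbb R^{d-1}$ has a finite lower derivative with respect to Lebesgue measure, almost everywhere with respect to itself. It is therefore absolutely continuous [Mattila (1995), Theorem 2.12].

Hence $\omega_c$ has a density $\theta$ with respect to $\mathcal H^{d-1}$ on a rectifiable set. Such a measure satisfies the hypothesis of Lemma 2.10, with $\theta=\theta(x)$, at $\omega_c$-a.e. $x$ [Ambrosio, Fusco and Pallara (2000), Theorem 2.83].

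Let $E_2$ be the set of $x\in E_1$ at which (2.18) holds with $c=G(x)$, for some unit vector $\nu(x)$ and some $\kappa(x),m(x)>0$. The suprema involved can be taken over rational $r$ and $z$, so $E_2$, $\nu$, $\kappa$ and $m$ are Borel. We have shown that $\omega_c$ is carried by $E_2$ for a.e. $c$. By (2.10), $E_2$ has full measure in $\{G>f\}$.

*Step 2: approximate differentiability.* By the theorems of Egorov and Lusin, $E_2$ is covered, up to a null set, by countably many compact sets $F\subset E_2$ on which $\nu$, $\kappa$ and $m$ are continuous and (2.18) is uniform in $x$.

Let $x\in F$, and let $y_n\in F\setminus\{x\}$ tend to $x$. Put $r_n=|y_n-x|$ and $\Delta_n=G(y_n)-G(x)$, and write $\nu,\kappa,m$ for the values at $x$. Passing to a subsequence, we may assume that $(y_n-x)\cdot\nu/r_n\to t\in[-1,1]$.

For $R\ge2$, put $z_n=x+Rr_n\nu$. By (2.6),
$$\Delta_n\,p_{G(y_n)}(z_n)\le V_{G(x)}(z_n)-V_{G(y_n)}(z_n)\le\Delta_n\,p_{G(x)}(z_n).$$
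By (2.18), the middle term divided by $r_n^2$ tends to $\kappa t(R-t/2)$. Also,
$$p_{G(y_n)}(z_n)/r_n\to m(R-t),\qquad p_{G(x)}(z_n)/r_n\to mR .$$
Letting $n\to\infty$ and then $R\to\infty$, we get $\Delta_n/r_n\to\kappa t/m$. Thus $G$ is differentiable along $F$. At every density point of $F$, it is approximately differentiable with
$$\nabla G=(\kappa/m)\,\nu\ne0. \tag{2.19}$$

*Step 3: differentiability.* We first note a nondegeneracy property. Suppose that $\operatorname{div}(A\nabla v)\ge a1_{\{v>0\}}$ with $a>0$, and that $0\le v\le\varepsilon s^2$, in $B(y,s)$. By (2.3),
$$|\{v>0\}\cap B(y,3s/4)|\le C\varepsilon s^d/a .$$
The $L^2$–$L^\infty$ bound for subsolutions then gives $v\le C(\varepsilon/a)^{1/2}\varepsilon s^2$ on $B(y,s/2)$. If $\varepsilon/a$ is small, this is at most $\varepsilon(s/2)^2$, and iteration gives $v(y)=0$.

Now let $x$ be a density point of $F$ with $G(x)>\bar f(x)$. Let $y\to x$, put $r=|y-x|$, and fix $\delta>0$. There are points $y^\pm\in F$ with $y^\pm=y\pm\delta r\nu+o(r)$.

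By the uniformity in (2.18), $V_{G(y^-)}(y)>0$ for small $r$, and $V_{G(y^+)}=o(r^2)$ on $B(y,\delta r/2)$. On this ball, $G(y^+)-f$ is bounded below by a positive constant. By nondegeneracy, $V_{G(y^+)}(y)=0$. Hence
$$G(y^-)<G(y)\le G(y^+).$$
Since $\delta$ is arbitrary, Step 2 shows that $G$ is differentiable at $x$.

*Step 4: conclusion.* Let $E_3\subset E_2$ be a Borel set of full measure on which (2.19) holds and on which $G$ is differentiable whenever $G>\bar f$. By (2.10) and Step 1, for a.e. $c$ the measure $\omega_c$ is carried by a Borel set
$$\Gamma_c\subset E_3\cap\{G=c\}\cap\partial C_c$$
at whose points Lemma 2.10 applies with $\theta=\theta(x)$. This set is rectifiable.

Theorem 2.1(i) follows from Step 1 and the last part of Lemma 2.4. Expansion (2.4) is the first line of (2.18). At a point where $G$ is differentiable with $\nabla G\neq0$, the boundary of $\{G>c\}$ has a tangent hyperplane, which proves Theorem 2.1(iii). Finally, (2.19) and Lemma 2.10 give $|\nabla G|=\rho(c-f)/\theta$ on $\Gamma_c$. This is (2.5). □

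## 3. Study of the exceptional sets in the Brownian case

In this section, $A=I$ and $\rho=1$. We first show that "almost every $c$" cannot be replaced by "every $c$," even when $f-c$ is bounded away from zero near the boundary.

**Example 3.1.** Let $d=2$. Let $\phi$ be holomorphic in the unit disc with $\log\phi'(\zeta)=\frac1{10}\sum_{k\ge0}\zeta^{2^k}$. Then $(1-|\zeta|^2)|\phi''/\phi'|\le2/5$. By Becker's criterion, $\phi$ maps the disc conformally onto a bounded Jordan domain $D$.

The lacunary series has no finite radial limits. By McMillan's theorem, almost every point of $\partial D$, with respect to harmonic measure, is a twist point. In particular, it is not the vertex of a truncated cone contained in $D$. For these facts, see Pommerenke (1992), Chapters 5, 6 and 8.

Let $\delta(\phi(\zeta))=(1-|\zeta|^2)|\phi'(\zeta)|$ be the conformal radius, which is comparable to the distance to $\partial D$. Liouville's equation $\Delta\log\delta=-4/\delta^2$ and direct differentiation give
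$$\Delta(\delta^2)=4|\nabla\delta|^2-8,\qquad |\nabla\delta|=\big|2\bar\zeta-(1-|\zeta|^2)\phi''/\phi'\big| .$$
Hence $\Delta(\delta^2)$ is bounded in $D$ and is at least $1$ near $\partial D$.

Put $u=\delta^21_D$. Since $|\nabla u|\le C\delta$, the distribution $\Delta u$ has no part on $\partial D$. Define $f=\lambda u-\Delta u$ on $D$ and $f=-1$ elsewhere. Then $f$ is bounded, $f\le-1/2$ near $\partial D$, and $u=R_\lambda(f1_D)$. Dynkin's formula gives $V_0=u$ and $C_0=D$. Thus, for $c=0$, there is almost surely neither a tangent nor an expansion (2.4) at the stopping point.

The second example shows that $\Gamma_c$ cannot be replaced by the whole boundary.

**Example 3.2.** Let $f=1_O$, where $O\subset\mathbb R^d$ is open, dense and of finite measure. Let $0<c<1$. Waiting until the exit from $O$ gives a positive gain, so $O\subset C_c$. By Lemma 2.3, $cR_\lambda1_{C_c}\le R_\lambda1_O$, and integration gives $|C_c|\le|O|/c$.

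Hence $\partial C_c=\mathbb R^d\setminus C_c$ has infinite Lebesgue measure for every $c\in(0,1)$. Nevertheless, by Theorem 2.1, for almost every such $c$ the process started in $C_c$ is stopped on a rectifiable set.

## APPENDIX

We prove the two real-variable lemmas used above. Fix an even function $\chi\in C_c^\infty(B_1)$ with integral one, and put $F^r(x)=\int F(x+rz)\chi(z)\,dz$. The norm $[\,\cdot\,]$ was defined in Section 2.4.

**Lemma A.1.** *Define $a(x,r)$ in one of the following two ways:*

(i) $a(x,r)=[F(x+r\,\cdot)-F^r(x)]$, *where* $F\in L^2(\mathbb R^d)$;

(ii) $a(x,r)=r^{-1}\|F(x+rz)-F^r(x)-rz\cdot\nabla F^r(x)\|_{L^2(B_1,dz)}$, *where* $F\in H^1(\mathbb R^d)$.

*Then, for almost every $x$, we have $a(x,r)\to0$ as $r\to0$, and $\int_0^1a(x,r)^2\,dr/r<\infty$.*

**Proof.** In case (i), convergence holds at the $L^2$-Lebesgue points of $F$. In case (ii), it holds at those of $\nabla F$, by Poincaré's inequality.

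Let $\eta\in C_c^\infty$ equal one on $B_1$, so that $[\Psi]\le\|\eta\Psi\|_{H^{-1/4}}$. Plancherel's theorem in the variable $x$ gives
$$\int a(x,r)^2dx\le C\int|\hat F(k)|^2\,|k|^{2s}N(rk)^2\,dk .$$
In case (i), $s=0$ and
$$N(k)=\big\|\eta(z)\big(e^{ik\cdot z}-\hat\chi(k)\big)\big\|_{H^{-1/4}}.$$
In case (ii), $s=1$ and
$$N(k)=|k|^{-1}\big\|e^{ik\cdot z}-\hat\chi(k)(1+ik\cdot z)\big\|_{L^2(B_1)}.$$
The function $\hat\chi$ decays rapidly and equals $1+O(|k|^2)$ near $0$. Hence $N(k)\le C\min(|k|,|k|^{-1/4})$ in both cases. Therefore $\int_0^\infty N(rk)^2\,dr/r\le C$, and $\iint a^2\,dx\,dr/r<\infty$. □

The next lemma is a version of the principle of Toro (1995) and David and Toro (2012). In our situation, it has a direct proof.

**Lemma A.2.** *Let $u:\mathbb R^d\to\mathbb R$ be continuous. Put $u_{x,r}=r^{-2}u(x+r\,\cdot)$ and*
$$\beta(x,r)=\inf_{\ell\text{ affine}}\big\|u_{x,r}-\tfrac12(\ell^+)^2\big\|_{L^2(B_1)}.$$
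*Let $\Gamma$ be the set of points $x$ with the following two properties.*

(i) *Every sequence $r_n\to0$ has a subsequence along which $u_{x,r_n}$ tends locally uniformly to $\frac12((\xi\cdot z)^+)^2$ for some $\xi\ne0$.*

(ii) $\int_0^1\beta(x,r)^2\,dr/r<\infty$.

*Then $\Gamma$ is covered by countably many compact sets, each of which admits a bi-Lipschitz map into $\mathbb R^{d-1}$.*

**Proof.** *Step 1: smooth approximating surfaces.* Choose a radial function $\psi\in C_c^\infty(B_{1/2})$ with $\int(z_1^+)^2\psi=0$ and $\int z_1^+\psi=1$. Define the smooth functions
$$\Phi(w,r)=\frac1r\int u(w+rz)\psi(z)\,dz,\qquad Q(s)=\frac12\int((s+z_1)^+)^2\psi(z)\,dz .$$
Then $Q(0)=0$ and $Q'(0)=1$. Fix $s_0\in(0,1/2)$ with $Q'\ge1/2$ on $[-2s_0,2s_0]$.

Let $x\in\Gamma$ and $b=b(x,r)=\beta(x,r)+r$. Choose an affine function $\ell$, depending on $x$ and $r$, with
$$\big\|u-\tfrac12(\ell^+)^2\big\|_{L^2(B(x,r))}\le b\,r^{2+d/2}.$$
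As at the start of the proof of Lemma 2.8, property (i) implies that, as $r\to0$, we have $b\to0$ and $\ell(x)=o(r)$, while $\xi=\nabla\ell$ stays in a compact subset of $\mathbb R^d\setminus\{0\}$. Below, $r$ is small and the constants depend on $x$.

For $w\in B(x,s_0r)$, put $s=\ell(w)/(r|\xi|)$, so that $|s|\le2s_0$. The derivatives of $\Phi$ at $(w,r)$ are integrals of $u$ against smooth kernels supported in $B(x,r)$. Replacing $u$ by $\frac12(\ell^+)^2$ in them, we get
$$\begin{aligned}\Phi&=r|\xi|^2Q(s)+O(br),&\nabla\Phi&=|\xi|Q'(s)\,\xi+O(b),\\ \partial_r\Phi&=|\xi|^2\big(Q(s)-sQ'(s)\big)+O(b),\quad&D^2\Phi&=r^{-1}Q''(s)\,\xi\otimes\xi+O(b/r).\end{aligned}$$
In particular, $|\nabla\Phi|\ge1/C$.

Let $Z_r(x)=\{w\in B(x,s_0r):\Phi(w,r)=0\}$. On this set, $s=O(b)$, and hence $\partial_r\Phi=O(b)$. By the intermediate value theorem, $Z_r(x)$ contains a point at distance $o(r)$ from $x$.

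For $w,w'\in Z_r(x)$, Rolle's theorem on the segment from $w$ to $w'$ gives
$$|\xi\cdot(w'-w)|\le Cb\,|w'-w|. \tag{A.1}$$
Taylor's formula and (A.1) then give $|\nabla\Phi(w,r)\cdot(w'-w)|\le Cb\,|w'-w|^2/r$.

Consider the vector field $W=-\partial_r\Phi\,\nabla\Phi/|\nabla\Phi|^2$, which does not depend on $x$. We have shown that there is $r_0=r_0(x)$ such that, for $r\le r_0$ and $w,w'\in Z_r(x)$,
$$|W(w,r)|\le\frac{s_0}{10},\qquad |W(w,r)\cdot(w'-w)|\le\frac{Cb^2}{r}\,|w'-w|^2. \tag{A.2}$$
By (A.1), we can choose $r_0$ rational and so small that the orthogonal projection of $Z_{r_0}(x)$ onto $\xi^\perp$ is bi-Lipschitz.

*Step 2: the flow.* The function $\Phi$ is constant along solutions of $dw/dr=W(w,r)$. Start a solution at a time $r_n$ from a point of $Z_{r_n}(x)$ within distance $s_0r_n/10$ of $x$. By (A.2), it exists up to time $r_0$ and satisfies $|w(r)-x|\le s_0r/10$. Letting $r_n\to0$ and using the Arzelà–Ascoli theorem, we obtain a solution $w_x$ on $(0,r_0]$ with
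$$w_x(r)\in Z_r(x),\qquad |w_x(r)-x|\le s_0r/10 .$$

*Step 3: the bi-Lipschitz map.* Divide $\Gamma$ into countably many sets $S$ of diameter at most $s_0r_0/2$ on which $r_0$ is constant and the quantity $C\int_0^{r_0}b^2\,dr/r$, with $C$ from (A.2), is bounded.

Let $x\ne x'$ belong to $S$, and put $r_1=2|x-x'|/s_0\le r_0$. Then
$$\tfrac35|x-x'|\le|w_x(r_1)-w_{x'}(r_1)|\le\tfrac75|x-x'| .$$
For $r\in[r_1,r_0]$, both $w_x(r)$ and $w_{x'}(r)$ lie in $Z_r(x)$. Hence (A.2) gives
$$\Big|\frac d{dr}\log|w_x(r)-w_{x'}(r)|\,\Big|\le\frac{2C\,b(x,r)^2}{r}.$$
Integrating over $[r_1,r_0]$, we see that $x\mapsto w_x(r_0)$ is bi-Lipschitz on $S$. Its image lies in $Z_{r_0}(\bar x)$ for any fixed $\bar x\in S$. Composing with the projection from Step 1, we obtain a bi-Lipschitz map of $S$ into $\mathbb R^{d-1}$. It extends to the closure of $S$. □

## REFERENCES

Ambrosio, L., Fusco, N. and Pallara, D. (2000). *Functions of Bounded Variation and Free Discontinuity Problems.* Oxford Univ. Press.

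Avellaneda, M. and Lin, F.-H. (1987). Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* **40** 803–847.

Belomestny, D., Rüschendorf, L. and Urusov, M. A. (2010). Optimal stopping of integral functionals and a "no-loss" free boundary formulation. *Theory Probab. Appl.* **54** 14–28.

Blank, I. (2001). Sharp results for the regularity and stability of the free boundary in the obstacle problem. *Indiana Univ. Math. J.* **50** 1077–1112.

Blank, I. and Hao, Z. (2015a). The mean value theorem and basic properties of the obstacle problem for divergence form elliptic operators. *Comm. Anal. Geom.* **23** 129–158.

Blank, I. and Hao, Z. (2015b). Reifenberg flatness of free boundaries in obstacle problems with VMO ingredients. *Calc. Var. Partial Differential Equations* **53** 943–959.

Blumenthal, R. M. and Getoor, R. K. (1968). *Markov Processes and Potential Theory.* Academic Press, New York.

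Caffarelli, L. A. (1998). The obstacle problem revisited. *J. Fourier Anal. Appl.* **4** 383–402.

Caffarelli, L. A., Fabes, E. B. and Kenig, C. E. (1981). Completely singular elliptic-harmonic measures. *Indiana Univ. Math. J.* **30** 917–924.

David, G. and Toro, T. (2012). Reifenberg parameterizations for sets with holes. *Mem. Amer. Math. Soc.* **215**, no. 1012.

De Angelis, T. and Peskir, G. (2020). Global $C^1$ regularity of the value function in optimal stopping problems. *Ann. Appl. Probab.* **30** 1007–1031.

De Angelis, T. and Stabile, G. (2019). On Lipschitz continuous optimal stopping boundaries. *SIAM J. Control Optim.* **57** 402–436.

Dorronsoro, J. R. (1985). A characterization of potential spaces. *Proc. Amer. Math. Soc.* **95** 21–31.

Figalli, A., Ros-Oton, X. and Serra, J. (2020). Generic regularity of free boundaries for the obstacle problem. *Publ. Math. Inst. Hautes Études Sci.* **132** 181–292.

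Gilbarg, D. and Trudinger, N. S. (2001). *Elliptic Partial Differential Equations of Second Order.* Springer, Berlin.

Hajłasz, P. and Malý, J. (2010). On approximate differentiability of the maximal function. *Proc. Amer. Math. Soc.* **138** 165–174.

Karatzas, I. (1984). Gittins indices in the dynamic allocation problem for diffusion processes. *Ann. Probab.* **12** 173–192.

Lamberton, D. and Zervos, M. (2013). On the optimal stopping of a one-dimensional diffusion. *Electron. J. Probab.* **18**, no. 34.

Lewy, H. and Stampacchia, G. (1969). On the regularity of the solution of a variational inequality. *Comm. Pure Appl. Math.* **22** 153–188.

Mattila, P. (1995). *Geometry of Sets and Measures in Euclidean Spaces.* Cambridge Univ. Press.

Monneau, R. (2003). On the number of singularities for the obstacle problem in two dimensions. *J. Geom. Anal.* **13** 359–389.

Monneau, R. (2009). Pointwise estimates for Laplace equation. Applications to the free boundary of the obstacle problem with Dini coefficients. *J. Fourier Anal. Appl.* **15** 279–335.

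Nadirashvili, N. (1997). Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. *Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)* **24** 537–549.

Peskir, G. (2019). Continuity of the optimal stopping boundary for two-dimensional diffusions. *Ann. Appl. Probab.* **29** 505–530.

Petrosyan, A., Shahgholian, H. and Uraltseva, N. (2012). *Regularity of Free Boundaries in Obstacle-Type Problems.* Amer. Math. Soc., Providence, RI.

Pommerenke, Ch. (1992). *Boundary Behaviour of Conformal Maps.* Springer, Berlin.

Rüschendorf, L. and Urusov, M. A. (2008). On a class of optimal stopping problems for diffusions with discontinuous coefficients. *Ann. Appl. Probab.* **18** 847–878.

Schaeffer, D. G. (1974). An example of generic regularity for a non-linear elliptic equation. *Arch. Rational Mech. Anal.* **57** 134–141.

Sturm, K.-T. (1996). Analysis on local Dirichlet spaces. III. The parabolic Harnack inequality. *J. Math. Pures Appl.* **75** 273–297.

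Toro, T. (1995). Geometric conditions and existence of bi-Lipschitz parameterizations. *Duke Math. J.* **77** 193–227.
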